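\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,url}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\prob}{{\bf P}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\epsilon}
\newcommand{\C}{{\mathcal C}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\Su}{{\mathcal S}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\one}{{\bf 1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Does hyperscaling hold for percolation in three dimensions?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove hyperscaling for bond percolation on $\Z^3$. At criticality, the
averaged two-point function at scale $n$ equals the square of the one-arm
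probability up to a factor $n^{o(1)}$. If one of the exponents
$\rho,\eta,\delta$ exists, then all three do, and $\delta+1=3\rho$ and
$1+\eta=2/\rho$. We also prove the subcritical relation $3\nu=2\Delta-\gamma$,
in a form that does not presuppose the existence of exponents. The main tool is
a new inequality, valid on every graph, for attaching a cluster to an open path.
\end{abstract}

\maketitle

\section{Introduction}
Consider Bernoulli bond percolation with parameter $p$ on $\Z^d$. Let $p_c$ be
the critical probability and $\C$ the open cluster of the origin. Write $B_n(x)$
and $\partial B_n(x)$ for the ball and the sphere of radius $n$ around $x$ in the
supremum norm $\|\cdot\|$, omitting $x$ when $x=0$, and put
$$ \pi(n)=\prob(0\lr\partial B_n)\, , \qquad \chi(n)=\sum_{x\in B_n}\prob(0\lr x)\, .$$
The exponents $\rho,\eta,\delta$ are defined, when they exist, by the following
relations at $p=p_c$:
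$$ \pi(n)=n^{-1/\rho+o(1)},\qquad \chi(n)=n^{2-\eta+o(1)},\qquad
\prob(|\C|\geq n)=n^{-1/\delta+o(1)}\, .$$
We allow $\rho$ and $\delta$ to be infinite. Can the dimension of the lattice be
recovered from these numbers?

Benjamini, Nachmias and Peres \cite{BNP} set two expectations side by side:
$p_c$ should be determined by the local geometry of a graph, and the critical
exponents by its global geometry. The first is Schramm's locality conjecture, now
a theorem of Easo and Hutchcroft \cite{EH}. A classical quantitative link
between exponents and global geometry is {\em hyperscaling}. It predicts that for
$d\leq6$,
\begin{equation}\label{hyper}
d\rho=\delta+1 \qquad\hbox{and}\qquad d-2+\eta=2/\rho\, .
\end{equation}

Kesten \cite{Kes} proved hyperscaling in the plane. In high dimensions
(\ref{hyper}) is false, since $\rho=1/2$, $\eta=0$ and $\delta=2$ there
\cite{HS,KNa,FH}. In every dimension the relations hold as inequalities in one
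direction \cite{Tas,BCKS}. Borgs, Chayes, Kesten and Spencer \cite{BCKS} derived
the opposite inequalities from the postulate that critical crossing probabilities
stay away from $1$. Here we prove the relations for $d=3$ with no such postulate.

Recall that the {\em correlation length} $\xi=\xi(p)$ is given by
$1/\xi=-\lim_n n^{-1}\log\pi(n)$, so that $\xi=\infty$ for $p\geq p_c$.

\begin{theorem}\label{main}
Consider bond percolation on $\Z^3$. As $n\to\infty$, uniformly over all $p$ with
$\xi(p)\geq n$, and in particular at $p=p_c$,
\begin{equation}\label{twopoint}
\chi(n)=n^{3+o(1)}\,\pi(n)^2\, .
\end{equation}
Moreover, uniformly over these $p$ and over $1\leq r\leq n$,
\begin{equation}\label{quasi}
\prob(B_r\lr\partial B_n)=n^{o(1)}\,\frac{\pi(n)}{\pi(r)}\, .
\end{equation}
\end{theorem}

Two points at distance $2n$ can be connected only if each has an open arm of
length $n$. By (\ref{twopoint}), for typical points in three dimensions the two
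arms account for the whole cost of the connection, up to a subpolynomial factor.
The theorem has the following consequences for the volume of the cluster.

\begin{theorem}\label{volume}
Consider bond percolation on $\Z^3$. At $p=p_c$,
\begin{equation}\label{tail}
\prob\big(|\C|\geq n^3\pi(n)\big)=n^{o(1)}\,\pi(n) \qquad\hbox{as } n\to\infty\, .
\end{equation}
If one of the exponents $\rho,\eta,\delta$ exists, then all three exist and
satisfy (\ref{hyper}) with $d=3$. Furthermore,
\begin{equation}\label{subcrit}
\frac{\big(\E|\C|^2\big)^2}{\big(\E|\C|\big)^3}=\xi(p)^{3+o(1)} \qquad\hbox{as } p\uparrow p_c\, .
\end{equation}
\end{theorem}

If $\E|\C|$, $\E|\C|^2/\E|\C|$ and $\xi$ diverge as powers of $1/(p_c-p)$ with
exponents $\gamma$, $\Delta$ and $\nu$, then (\ref{subcrit}) is the hyperscaling
relation $3\nu=2\Delta-\gamma$.

Both theorems rest on Lemma \ref{attach}. Roughly, it says that if the cluster of
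a vertex contains a path, then up to logarithmic factors it is at least as likely
to reach a given target as the path is to reach that target in an independent
configuration.

This is a version for paths of the inequality
$\prob(o\lr b)\geq\prob(o\lr A)\min_{a\in A}\prob(a\lr b)$. Kozma and Nitzan
\cite{KNi} conjectured that inequality and showed that it implies the absence of
percolation at $p_c$ on $\Z^d$. It has recently been proved, see
\cite{Led,OA1,BR,Gou}. Their inequality credits the cluster with the connections
of a single vertex, while ours credits it with those of a whole path, and this
gain is what we need. We do not use their inequality. We do borrow from
\cite{OA2} the idea of weighting closed edges by the drop they cause in the
conditional success probability of a search.

\subsection{Further discussion.}
The dimension enters as follows. Suppose first that $n\pi(n)$ grows polynomially,
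so that a path of length $n$ meets many points of large clusters. If
(\ref{twopoint}) failed, these points would lie in many different clusters. By
Lemma \ref{attach} an open path would absorb them, and its own cluster would be
too large. Suppose instead that $n\pi(n)$ does not grow. Then we use the fact that
$\chi(n)$ grows at least linearly below the correlation length, together with the
identity $n^d\pi(n)^2=n\,(n\pi(n))^2$, which holds precisely when $d=3$.

Hyperscaling is often described through the number of clusters crossing an
annulus, which grows polynomially in high dimensions \cite{Aiz}. If $\rho$ exists
and is finite on $\Z^3$, then the expected maximal number of edge-disjoint open
paths from $B_n$ to $\partial B_{2n}$ at $p_c$ is at most $n^{o(1)}$. Indeed,
cover $B_n$ by $O(n^{3\eps})$ boxes of radius $n^{1-\eps}$. By (\ref{quasi}) each
is connected to distance $n/2$ with probability at most $1/2$. By the BK
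inequality it therefore contributes at most one path in expectation.

Cerf \cite{Cerf} bounded the two-point function from below by the one-arm
probability at a polynomially larger scale, and Hutchcroft \cite{Hut} established
hyperscaling for long-range percolation in low effective dimension. We do not
prove that the exponents exist on $\Z^3$, and we do not treat the relations
involving the exponent $\beta$. It would be interesting to replace the factors
$n^{o(1)}$ by constants, and the average in (\ref{twopoint}) by a pointwise
estimate.

We use the following standard facts, all found in \cite{Gri}: the Harris and BK
inequalities, uniqueness of the infinite cluster, the fact that $\xi(p)$ is finite
for $p<p_c$ and tends to infinity as $p\uparrow p_c$, and the bound
$\pi(n)\leq Cn^{d-1}e^{-n/\xi}$ with $C$ independent of $p$.

\section{Attaching a cluster to a path}
Consider bond percolation with parameter $p$ on a locally finite graph $G$, and
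let $O$ be a finite set of vertices. Let $\PP_1,\ldots,\PP_J$ be finite families
of self-avoiding paths starting in $O$, such that paths from different families
have no edge in common. The {\em type} of a path is the ordered pair of its
endpoints. Assume that each family has at most $m$ types.

From each family that contains an open path we {\em select} one, as follows.
Choose a type uniformly among those of its open paths, and then choose uniformly
an open path of that type in the family. Let $\Gamma$ be the set of vertices on
the selected paths.

\begin{lemma}\label{attach}
Let $T$ be a set of vertices, and for a deterministic set $S$ write
$u(S)=\prob(S\lr T)$. There is an absolute constant $C$ such that for every
integer $\lambda\geq1$,
$$ \E\, u(\Gamma)\leq C\lambda\log(2m)\,u(O)+CmJ\,2^{-\lambda}\, .$$
\end{lemma}

\begin{proof}
By exhaustion we may assume that $G$ is finite, and we may assume
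$O\cap T=\emptyset$. Identify the vertices of $O$ to one vertex $o$, keeping all
edges and remembering the original types. This leaves $u(O)$ unchanged and can
only increase $u(\Gamma)$. The paths still use each edge at most once. We write
$\omega^e$ and $\omega_e$ for the configuration $\omega$ with $e$ opened and
closed, respectively.

In each family, order the types uniformly at random, and then order the paths
within each type uniformly at random. The selection is obtained by taking the
first open path of each family. We fix the orders until the last step.

\medskip\noindent{\em Cores.}
A {\em bridge} is an open edge lying on no open cycle. Delete all bridges from the
open subgraph, and let $B$ be the union of the components that contain $o$ or meet
$\Gamma$. The {\em core} $\beta(\omega)$ is the set $B$ together with the states
of all edges having both endpoints in $B$. It determines the selected paths. The
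set $B$ is connected by open edges within $B$, so each open cluster of
$G\setminus B$ is joined to $B$ by at most one open edge.

Fix a possible core $\beta$ whose vertex set $B$ is disjoint from $T$. Consider
the configurations that agree with $\beta$ inside $B$ and in which each open
cluster of $G\setminus B$ is joined to $B$ by at most one open edge. Call a
cluster that is joined to $B$ a {\em branch}, and call the joining edge its
{\em stem}. An open path from one of the families enters at most one branch. A
branch is {\em harmful} if it meets $T$, or if it is entered by an open path of
some family that precedes the path selected by $\beta$ in that family. (If $\beta$
selects no path in a family, every path of the family counts as preceding.) Among
these configurations define the events
\begin{align*}
\FF_\beta&=\{\hbox{no branch is harmful}\}\, ,\\
\Su_\beta&=\{\hbox{exactly one branch is harmful, and it meets $T$}\}\, ,\\
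\UU_\beta&=\{\hbox{at most one branch is harmful}\}\, .
\end{align*}
Then $\FF_\beta=\{\beta(\omega)=\beta,\ o\not\lr T\}$, and $\UU_\beta$ is
decreasing in the edges that do not lie inside $B$. We claim that
\begin{equation}\label{onecore}
u(B)\,\prob(\FF_\beta)\leq(1+12\lambda)\,\prob(\Su_\beta)+24\cdot2^{-\lambda}\,\prob(\UU_\beta)\, .
\end{equation}

\medskip\noindent{\em The search.}
Explore the open cluster of $T$ by a fixed rule. At step $t$, query a new edge
$e_t$ from a reached vertex to an unreached one, which we call the head of $e_t$.
Stop when $B$ is reached or no such edge remains. Let $h_t$ be the conditional
probability of $\{T\lr B\}$ given the first $t$ answers. Then $h_0=u(B)$, the
final value of $h$ is $\one_{\{T\lr B\}}$, and
$$ h_t-h_{t-1}=(\omega(e_t)-p)\,d_t\, ,$$
where $e_t$ and $d_t\in[0,1]$ are determined by the first $t-1$ answers. We put
$d_t=0$ after the search stops.

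Let $\DD=\FF_\beta\cup\Su_\beta$. Averaging over the state of $e_t$ gives
\begin{align*}
\prob(\Su_\beta)-u(B)\prob(\DD)
&=\sum_t\E\Big[p(1-p)\,d_t\big(\one_\DD(\omega^{e_t})-\one_\DD(\omega_{e_t})\big)\Big]\\
&\geq-\E[X\one_\DD]\, ,
\end{align*}
where $X$ is the sum of $p\,d_t$ over those $t$ for which $e_t$ is closed and
$\omega^{e_t}\notin\DD$.

Suppose that $\omega\in\FF_\beta$ and that we open a queried edge. Either the
branches do not change, or one branch meeting $T$ is created. Hence $X=0$ on
$\FF_\beta$, and
\begin{equation}\label{drift}
u(B)\,\prob(\FF_\beta)\leq\prob(\Su_\beta)+\E[X\one_{\Su_\beta}]\, .
\end{equation}

\medskip\noindent{\em Bounding $X$.}
Let $\omega\in\Su_\beta$, and let $f_0$ be the stem of the harmful branch. If the
head of $e_t$ lies in the harmful branch, or in a cluster not joined to $B$, then
$\omega^{e_t}\in\Su_\beta$. So an edge $e$ contributing to $X$ is closed and has
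its head either in $B$ or in a harmless branch. In the first case put $f(e)=e$,
and in the second let $f(e)$ be the stem of that branch. In both cases
$f(e)\neq f_0$.

Colour the edges between $B$ and its complement red or blue by independent fair
coins. Reveal the edges inside $B$ and the red edges. Reveal also every edge
touching an open cluster of $G\setminus B$ that is joined to $B$ by an open red
edge. Let $\HH$ be the event that none of these clusters meets $T$. Let $X'_t$ be
the sum of $p\,d_i$ over those $i\leq t$ for which $e_i$ has been revealed, and
let $X'$ be its final value. With probability $1/4$ the edge $f(e)$ is red and
$f_0$ is blue. In that case $e$ is revealed and $\HH$ occurs. Therefore
\begin{equation}\label{colour}
\E[X\one_{\Su_\beta}]\leq4\,\E[X'\one_{\Su_\beta\cap\HH}]
\leq12\lambda\,\prob(\Su_\beta)+4\,\E\big[(X'-3\lambda)_+\one_{\UU_\beta\cap\HH}\big]\, .
\end{equation}

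Condition on the colours, on revealed data for which $\HH$ holds, and on
$\UU_\beta$. We keep the same functions $h_t$ of the answers. Any revealed edge
queried by the search is closed, so such a step does not change $h_t+X'_t$. Since
$\UU_\beta$ is decreasing, the Harris inequality shows that any other queried edge
is open with conditional probability at most $p$, given the earlier answers.
Thus $h_t+X'_t$ is a supermartingale under the conditioned law.

As $0\leq h_t\leq1$, the expected increase of $X'$ after any stopping time is at
most $1$. The steps of $X'$ are at most $1$, so Markov's inequality and induction
show that $X'>3j$ has conditional probability at most $2^{-j}$. The last
expectation in (\ref{colour}) is therefore at most
$6\cdot2^{-\lambda}\prob(\UU_\beta)$. Together with (\ref{drift}), this proves
(\ref{onecore}).

\medskip\noindent{\em Summing over cores.}
If $\omega\in\UU_\beta$, then either $\beta=\beta(\omega)$, or
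$\beta=\beta(\omega_f)$ where $f$ is the stem of the harmful branch. Since $f$ is
a bridge, $\beta(\omega_f)$ is determined by $\omega$ and the paths selected in
$\omega_f$. Closing $f$ affects the selection in at most one family. If a type of
that family still has an open path, then both its endpoints are on the same side
of $f$, so no open path of that type used $f$. Hence the new selected path, if
there is one, is determined by its type. It follows that
$$ \sum_\beta\prob(\UU_\beta)\leq1+J(m+1)\, .$$

If $\omega\in\Su_\beta$, then in addition $f$ is an open pivotal edge for
$\{o\lr T\}$. List these pivotal edges as $f_1,f_2,\ldots$, starting from $o$. The
open paths of the families in $\omega_{f_i}$ form an increasing sequence of sets.
Any such path that is not open in $\omega_{f_1}$ uses $f_1$, so only one family
varies with $i$. Its sets of available types are nested and do not depend on the
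orders. Under a uniform order, the expected number of distinct minima of nested
subsets of an $m$-element set is at most $1+\frac12+\cdots+\frac1m$. So, after
averaging over the orders,
$$ \sum_\beta\prob(\Su_\beta)\leq(2+\log m)\,u(O)\, .$$
Finally, $\Gamma\subset B$ gives
$\E\,u(\Gamma)\leq u(O)+\sum_\beta u(B)\prob(\FF_\beta)$. The lemma follows by
summing (\ref{onecore}) and averaging over the orders.
\end{proof}

By averaging, the lemma also holds when $T$ is a random set independent of the
percolation. We will use it for large $n$, with $m,J\leq n^{10}$ and $\lambda$ of
order $\log n$, in the form
\begin{equation}\label{use}
\E\,u(\Gamma)\leq C\log^2n\;u(O)+n^{-100}\, .
\end{equation}

\section{Proof of Theorem \ref{main}}
From now on the graph is $\Z^3$. We fix a small $\eps>0$. Constants $c,C>0$ depend
only on $\eps$, and $n$ is large in terms of $\eps$ only. We write $a\lesssim b$ if
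$a\leq n^{o(1)}b$ uniformly in $p$, and $a\approx b$ if also $b\lesssim a$. For
real $t\geq0$ put $\pi(t)=\pi(\lfloor t\rfloor)$, and let
$$ \Psi(r)=\pi(0)+\pi(1)+\cdots+\pi(r-1)\, .$$
The function $\Psi$ is non-decreasing, $\Psi(r)/r$ is non-increasing, and
$\pi(t)\leq\Psi(r)/t$ for $0<t\leq r$. Since
$\prob(0\lr x)\leq\pi(\|x\|/2)^2$, for all $r\geq1$ we have
\begin{equation}\label{easy}
\chi(r)\leq Cr\,\Psi(r)^2\, .
\end{equation}
Our main task is to reverse this inequality.

A {\em segment} of size $s$ with origin $x$ is a self-avoiding path from $x$ that
ends at its first visit to $\partial B_s(x)$. Its {\em marks} are its first visits
to $\partial B_j(x)$ for $j=1,\ldots,s$. The $i$th and $j$th marks are at distance
at least $|i-j|$, so for each mark $y$,
\begin{equation}\label{marks}
\sum_{\hbox{\scriptsize marks }z}\pi(\|y-z\|/2)\leq4\Psi(s)\, .
\end{equation}

The first lemma is a standard consequence of the BK inequality.

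\begin{lemma}\label{bk}
Let $T$ be a deterministic set, or a random set containing the vertices
independently, and let $u(x)=\prob(x\lr T)$. Then
$$ \prob(x\lr T,\ y\lr T)\leq u(x)u(y)+
\min\Big\{\prob(x\lr y),\ \pi(\|x-y\|/2)\big(u(x)+u(y)\big)\Big\}\, .$$
If $T$ is a single vertex, the term $u(x)u(y)$ may be omitted.
\end{lemma}
\begin{proof}
If $x$ and $y$ lie in different clusters, their connections to $T$ occur
disjointly, which has probability at most $u(x)u(y)$. This is impossible if $T$ is
a single vertex. Otherwise there are edge-disjoint open paths from some vertex $z$
to $x$, to $y$ and to $T$. One of $x,y$ is at distance at least $\|x-y\|/2$ from
$z$. That vertex has an arm of this length, and the other is connected to $T$
disjointly from the arm. Now apply the BK inequality.
\end{proof}

The next lemma says that a bounded number of steps along segments leads to a well
spread position. Its proof uses entropy inequalities for sums in the manner of
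\cite{KV,Tao}. We write $H$ for entropy, $I$ for mutual information and $D$ for
the relative entropy between two laws.

\begin{lemma}\label{spread}
There is an integer $k=k(\eps)$ with the following property. Let $s\leq n$, and
let $V_1,V_2,\ldots$ be independent copies of a random vector $V\in\Z^3$. Assume
that $\|V\|$ is uniform on $\{1,\ldots,s\}$ and that the law of $V$ is invariant
under permutations and sign changes of the coordinates. Then
$$ H(V_1+\cdots+V_k)\geq3\log s-\tfrac{\eps}{4}\log n\, .$$
\end{lemma}
\begin{proof}
Let $S$ be a sum of $\ell$ independent copies of $V$. If $A$ is independent of
$S$, then $I(A;S+A)=H(S+A)-H(S)$. For $A=V$ this quantity is non-increasing in
$\ell$, by the data processing inequality. So it is at most
$H(S+V)/\ell\leq4\ell^{-1}\log n$. Moreover,
$$ I(A;S+A)\leq\sum_v\prob(A=v)\,D(S+v\,\|\,S+V)\, ,$$
with equality when $A=V$. Hence $I(A;S+A)\leq24\ell^{-1}\log n$ whenever the law
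of $A$ is at most $6$ times that of $V$.

For $i=1,2,3$, let $A_i$ have the law of $V$ conditioned on its $i$th coordinate
being equal to $\|V\|$. This event has probability at least $1/6$. Take
$A_1,A_2,A_3$ independent, and obtain $A_{i+3}$ from $A_i$ by changing the signs
of the other two coordinates. The sum $A=A_1+\cdots+A_6$ equals
$2(\|A_1\|,\|A_2\|,\|A_3\|)$, so $H(A)\geq3\log(s/6)$. Let $S_1,\ldots,S_6$ be
copies of $S$, independent of each other and of the $A_i$, and let $\Sigma$ be
their sum. By data processing and subadditivity of entropy,
$$ H(A)-H(\Sigma)\leq I(A;\Sigma+A)\leq\sum_{i=1}^6I(A_i;S_i+A_i)
\leq144\,\ell^{-1}\log n\, .$$
Take $\ell=\lceil1000/\eps\rceil$ and $k=6\ell$.
\end{proof}

We can now reverse (\ref{easy}) at scales where $r\pi(r)$ grows.

\begin{proposition}\label{growth}
Let $1\leq s\leq r\leq n$ be integers such that
$$ r\leq n^\eps s\, ,\qquad s\pi(s)\geq\Psi(s)/\log n\, ,\qquad
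r\pi(r)\geq n^{\eps^2/2}\,\Psi(s)\, .$$
Then $\chi(2r)\geq n^{-4\eps}\,r\,\Psi(s)^2$.
\end{proposition}

\begin{proof}
Write $\Psi=\Psi(s)$ and $M=\Psi/r$. The last hypothesis implies
$r\geq n^{\eps^2/2}s$. It suffices to derive a contradiction from
\begin{equation}\label{contra}
\chi(2r)<n^{-\eps}s^3M^2\, .
\end{equation}
By uniqueness of the infinite cluster and the Harris inequality,
$\prob(0\lr x)\geq\prob(|\C|=\infty)^2$. So (\ref{contra}) implies
$\prob(|\C|=\infty)<M$. Let $T$ contain each vertex independently, with a density
chosen by continuity so that $\prob(x\lr T)=M$ for every $x$. As before, let
$u(S)=\prob(S\lr T)$.

Apply (\ref{use}) with $O=\{0\}$ and the single family of all segments of size $r$
with origin $0$. This family contains an open path with probability $\pi(r)$.
Since $M\geq1/n$, there is a deterministic segment $\gamma$ of size $r$ with
\begin{equation}\label{small}
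u(\gamma)\leq C\log^2n\;\frac{M}{\pi(r)}\leq Cn^{-\eps^2/2}\log^2n\, .
\end{equation}
We will show that $u(\gamma)\geq c(\log n)^{-5k}$, with $k$ from Lemma
\ref{spread}. A second moment argument on $\gamma$ itself does not suffice,
because (\ref{contra}) controls $\prob(x\lr y)$ only for typical pairs. We
therefore first move pieces of $\gamma$ to random positions.

\medskip\noindent{\em Moving a segment.}
Let $\sigma$ be a segment of size $s$, and put $\kappa=(\Psi\log^2n)^{-1}$. Retain
each mark of $\sigma$ independently with probability $\kappa$. In a fresh
configuration, select a path from the family of all segments of size $s$ whose
origin is a retained mark. This path is the result of the {\em move}. If the family
has no open path, the segment dies.

Let $Z$ be the number of retained marks $x$ with $x\lr\partial B_s(x)$. Then
$$ q:=\E Z=\kappa s\pi(s)\geq(\log n)^{-3}\, .$$
Consider two marks $x\neq y$. If $\|x-y\|>s/4$, the probability that both have
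such arms is at most $\pi(s/8)^2$. Otherwise both arms meet
$\partial B_{\lceil s/2\rceil}(x)$, and Lemma \ref{bk} bounds the probability by
$\pi(s/4)^2+2\pi(s/4)\pi(\|x-y\|/2)$. Using (\ref{marks}), we get
$$ \E[Z(Z-1)]\leq C\kappa^2\Psi^2=C(\log n)^{-4}=o(q)\, .$$

Call the path selected from the family of all segments of size $s$ with origin
$0$, conditioned to exist, a {\em standard segment}. An {\em ideal move} replaces
$\sigma$ by an independent standard segment, translated to start at a uniformly
chosen mark of $\sigma$. The sub-probability law of the result of a move and $q$
times the law of the result of an ideal move receive the same contribution from
$\{Z=1\}$. Their $\ell^1$ distance is therefore at most
$\prob(Z\geq2)+\E[Z;Z\geq2]=o(q)$, uniformly in $\sigma$. Consequently, the law
after $k$ moves is within $o(q^k)$ of $q^k$ times the law after $k$ ideal moves.

After $k$ ideal moves, a uniformly chosen mark is distributed as
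$x_0+V_1+\cdots+V_k$. Here $x_0$ is a uniform mark of $\sigma$, the $V_i$ are
uniform marks of standard segments, and all are independent. The $V_i$ satisfy the
assumptions of Lemma \ref{spread}. So the law $\mu$ of this sum has entropy at
least $3\log s-\frac\eps4\log n$, and it is supported on at most $Cs^3$ points.
The set $A=\{x:\mu(x)>n^\eps s^{-3}\}$ has at most $n^{-\eps}s^3$ points, whence
$$ H(\mu)\leq\log2+\log(Cs^3)-\mu(A)\,\eps\log n\, .$$
Thus $\mu(A)\leq1/4+o(1)$.

Let $w(x)$ be the probability that $\sigma$ survives $k$ true moves and that $x$
is a mark of the final segment. Then $w/(sq^k)$ is within $o(1)$ of $\mu$ in
$\ell^1$. Hence the set $W=\{x:0<w(x)\leq2sq^k\,n^\eps s^{-3}\}$ satisfies
\begin{equation}\label{weights}
\tfrac12\,sq^k\leq\sum_{x\in W}w(x)\leq2sq^k\, .
\end{equation}

\medskip\noindent{\em Moving many segments.}
Let $J=\lfloor r/(10ks)\rfloor$. For $0\leq j<J$, the path $\gamma$ contains a
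segment $\sigma_j$ of size $s$ whose origin $z_j$ satisfies $\|z_j\|=10ksj$. Move
each $\sigma_j$ independently $k$ times. All segments descending from $\sigma_j$
lie in $B_{(k+1)s}(z_j)$, and these boxes are disjoint subsets of $B_r$.

Let $\Gamma_i$ be the union of the surviving segments after $i$ moves. Given
$\Gamma_i$ and the retained marks, we may apply (\ref{use}) with $O$ the set of
all retained marks and with one family for each $j$. Since $O\subset\Gamma_i$ and
$\Gamma_0\subset\gamma$, we obtain
\begin{equation}\label{iterate}
\E\,u(\Gamma_k)\leq C(\log n)^{2k}\big(u(\gamma)+n^{-100}\big)\, .
\end{equation}

Let $w_j$ and $W_j$ be the function and the set associated with $\sigma_j$ as
above. In a further independent configuration, let $Y$ count the pairs $(j,x)$
such that $x\in W_j$, the vertex $x$ is a mark of the final $j$th segment, and
$x\lr T$. Note that $\Psi/(20k)\leq JsM\leq\Psi$. By (\ref{weights}),
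$$ \E Y\geq\tfrac12\,Jsq^kM\geq c\,q^k\Psi\, .$$
Each segment survives with probability at most $2q^k$. By Lemma \ref{bk} and
(\ref{marks}), the terms of $\E Y^2$ with equal indices contribute at most
$$ 2Jq^k\big(s^2M^2+8s\Psi M\big)\leq18\,q^k\Psi^2\, .$$
Different segments move independently. So by Lemma \ref{bk} and (\ref{contra}),
each pair $j\neq j'$ contributes at most
\begin{align*}
\sum_{x\in W_j}\sum_{y\in W_{j'}}w_j(x)w_{j'}(y)\big(M^2+\prob(x\lr y)\big)
&\leq4s^2q^{2k}\big(M^2+n^\eps s^{-3}\chi(2r)\big)\\
&\leq8s^2q^{2k}M^2\, .
\end{align*}
Therefore $\E Y^2\leq26\,q^k\Psi^2$, and
$$ \E\,u(\Gamma_k)\geq\prob(Y>0)\geq\frac{(\E Y)^2}{\E Y^2}\geq c\,q^k\geq c(\log n)^{-3k}\, .$$
With (\ref{iterate}) this gives $u(\gamma)\geq c(\log n)^{-5k}$, contradicting
(\ref{small}).
\end{proof}

It remains to carry this estimate to larger scales. Put
$$ N(s)=\frac{s\,\chi(s)}{\Psi(s)\log^2n}\, .$$

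\begin{lemma}\label{mass}
Let $1\leq s\leq n$, and let $O$ be a set of at most $n^4$ vertices disjoint from
$B_{2s}(z)$. Then
$$ \sum_{y\in B_{3s}(z)}\prob(O\lr y)\geq c\,N(s)\,\prob\big(O\lr B_s(z)\big)-n^{-90}\, .$$
\end{lemma}
\begin{proof}
Let $\gamma$ be a self-avoiding path from $O$ to $B_s(z)$. Read backwards, it
contains a segment of size $s$ whose marks lie in $B_{2s}(z)$. Apply the second
moment method to the number of marks connected to $y$. Lemma \ref{bk} with
$T=\{y\}$ and (\ref{marks}) give
$$ \prob(\gamma\lr y)\geq\frac1{8\Psi(s)}\sum_{\hbox{\scriptsize marks }x}\prob(x\lr y)\, .$$
Hence $\sum_{y\in B_{3s}(z)}\prob(\gamma\lr y)\geq s\chi(s)/(8\Psi(s))$. Now apply
(\ref{use}) with $T=\{y\}$ to the family of all such paths inside a large box. Sum
over $y$ and let the box exhaust $\Z^3$.
\end{proof}

We also need a coarse version of Hammersley's classical bound. For integers
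$s\geq1$ and $\ell\geq2$,
\begin{equation}\label{hammersley}
\Sigma_\ell:=\sum_{\|v\|=\ell}\prob\big(B_s\lr B_s(sv)\big)\geq e^{-\ell s/\xi}\, .
\end{equation}
To see this, follow a self-avoiding open path from $0$ to $\partial B_{j\ell s}$,
and put $v_0=0$. From its current point in $B_s(sv_i)$, continue until the path
first hits $\partial B_{\ell s}(sv_i)$. The hitting point lies in $B_s(sv_{i+1})$
for some $v_{i+1}$ with $\|v_{i+1}-v_i\|=\ell$. This can be done $j$ times, so the
BK inequality gives $\pi(j\ell s)\leq\Sigma_\ell^j$. Letting $j\to\infty$ proves
(\ref{hammersley}).

\begin{lemma}\label{extend}
If $n\leq\xi$ and $1\leq s\leq n/20$, then
$$ \chi(n)\geq\frac{c\,n}{\log^4n}\Big(\frac{\chi(s)}{s\Psi(s)}\Big)^2\, .$$
\end{lemma}
\begin{proof}
Let $7\leq\|v\|\leq n/s-6$. Apply Lemma \ref{mass} with $O=\{y\}$ and $z=0$, and
then with $O=B_s$ and $z=sv$. We get
$$ \sum_{x\in B_{3s}}\ \sum_{y\in B_{3s}(sv)}\prob(x\lr y)
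\geq c\,N(s)^2\,\prob\big(B_s\lr B_s(sv)\big)-n^{-80}\, .$$
Sum over $v$. The left side sums to at most $Cs^3\chi(n)$. By (\ref{hammersley})
and $N(s)\geq(\log n)^{-2}$, the right side sums to at least $c\,(n/s)N(s)^2$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Assume $n\leq\xi$. We first show that
\begin{equation}\label{reverse}
\chi(n)\geq n^{1-17\eps}\,\Psi(n)^2\, .
\end{equation}
Let $K$ be the power of two in $(n^\eps/2,n^\eps]$. Call an integer $i\geq0$
{\em growing} if $K^{i+1}\leq n/100$ and $\Psi(K^{i+1})\geq K^\eps\Psi(K^i)$. If
no integer is growing, then $\Psi(n)\leq100n^{2\eps}$, and (\ref{reverse}) follows
from Lemma \ref{extend} with $s=1$.

Otherwise, let $i$ be the largest growing integer. Then
$\Psi(n)\leq100n^{3\eps}\Psi(K^i)$. We have $\Psi(2t)\leq\Psi(t)+t\pi(t)$ for all
$t$, and $(1+1/\log n)^{\log_2n}\leq5$. So there is a smallest power of two
$s\in[K^i,K^{i+1})$ with $s\pi(s)\geq\Psi(s)/\log n$, and it satisfies
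$\Psi(s)\leq5\Psi(K^i)$. The same bound on $\Psi(2t)$ gives a power of two
$r\in[s,K^{i+1})$ with
$$ r\pi(r)\geq\frac{\Psi(K^{i+1})-\Psi(s)}{\log_2n}\geq n^{\eps^2/2}\,\Psi(s)\, .$$
Proposition \ref{growth} applies to $s$ and $r$, and
$\Psi(2r)\leq2n^\eps\Psi(s)$. Lemma \ref{extend} at scale $2r$ now yields
$$ \chi(n)\geq\frac{c\,n^{1-10\eps}}{\log^4n}\,\Psi(s)^2\, ,$$
which proves (\ref{reverse}). Since $\eps$ is arbitrary, (\ref{easy}) and
(\ref{reverse}) give
\begin{equation}\label{both}
\chi(r)\approx r\,\Psi(r)^2\qquad\hbox{and}\qquad N(r)\approx r^2\,\Psi(r)
\qquad\hbox{for } 1\leq r\leq n\, .
\end{equation}

Next, (\ref{hammersley}) with $s=n$ and $\ell=5$ shows that
$\prob(B_n\lr\partial B_{4n})\geq c$. Lemma \ref{mass} with $O=\partial B_{4n}$,
$z=0$ and $s=n$ then gives $n^3\pi(n)\gtrsim n^2\Psi(n)$. Hence
\begin{equation}\label{regular}
\Psi(n)\approx n\,\pi(n)\, ,
\end{equation}
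and (\ref{twopoint}) follows from (\ref{both}).

The lower bound in (\ref{quasi}) holds because
$\pi(n)\leq\pi(r)\prob(B_r\lr\partial B_n)$ by independence. For the upper bound,
note that $\pi(n/6)\lesssim\pi(n)$ by (\ref{regular}). This settles the case
$r>n/6$. If $r\leq n/6$, apply Lemma \ref{mass} with $O=\partial B_n$, $z=0$ and
$s=r$. The error term is negligible, as $\pi(n)\gtrsim1/n$. We obtain
$$ r^3\pi(n/2)\gtrsim r^2\Psi(r)\,\prob(B_r\lr\partial B_n)
\geq r^3\pi(r)\,\prob(B_r\lr\partial B_n)\, ,$$
and $\pi(n/2)\lesssim\pi(n)$ completes the proof. \qed

\section{Proof of Theorem \ref{volume}}
By (\ref{both}), (\ref{regular}) and the monotonicity of $\Psi$, for
$1\leq a\leq b\leq\xi$ we have
\begin{equation}\label{compare}
\pi(a)\leq b^{o(1)}\,\frac ba\,\pi(b)\qquad\hbox{and}\qquad
\chi(a)\leq b^{o(1)}\,\frac ab\,\chi(b)\, .
\end{equation}

Let $p=p_c$ and $m=n^3\pi(n)$. By Markov's inequality and (\ref{twopoint}),
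$$ \prob(|\C|\geq m)\leq\pi(n)+\chi(n)/m\lesssim\pi(n)\, .$$
For the lower bound, let $r=\lceil n^{1+\eps}\rceil$ and $Y=|\C\cap B_r|$, so that
$\E Y=\chi(r)$. Splitting according to whether $0\lr\partial B_n$, we find
$$ \E[Y;\,Y<m]\leq\chi(n)+m\pi(n)\lesssim\chi(n)\lesssim n^{-\eps}\chi(r)\, .$$
Lemma \ref{bk} with $T=\{0\}$ gives
$$ \E Y^2\leq2\chi(r)\sum_{x\in B_{2r}}\pi(\|x\|/2)\leq C\chi(r)\,r^2\Psi(r)
\lesssim\chi(r)\,r^3\pi(r)\, .$$
By the Cauchy--Schwarz inequality and (\ref{compare}),
$$ \prob(Y\geq m)\geq\frac{\chi(r)^2}{4\,\E Y^2}\gtrsim\pi(r)\gtrsim n^{-\eps}\pi(n)\, .$$
Since $\eps$ is arbitrary, this proves (\ref{tail}).

By (\ref{twopoint}), the exponent $\eta$ exists if and only if $\rho$ does, and
then $2-\eta=3-2/\rho$. Note that $n^2\lesssim n^3\pi(n)\leq n^3$. If $\rho$
exists, then (\ref{tail}) and the monotonicity of the tail show that $\delta$
exists and equals $3\rho-1$. If $\delta$ exists, then (\ref{tail}) reads
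$\pi(n)\approx(n^3\pi(n))^{-1/\delta}$, so $\rho$ exists and equals
$(\delta+1)/3$.

Finally, let $p\uparrow p_c$, and put $n=\lfloor\xi\rfloor$ and
$R=\lceil100\,\xi\log\xi\rceil$. Since $\pi(j)\leq Cj^2e^{-j/\xi}$, the vertices
outside $B_R$ contribute $o(1)$ to $\sum_x\pi(\|x\|/2)$. Also
$\Psi(R)\approx\Psi(n)$. Hence (\ref{easy}), (\ref{both}) and (\ref{regular}) give
$$ \E|\C|\approx\chi(n)\approx n^3\pi(n)^2\, ,$$
and Lemma \ref{bk} gives
$$ \E|\C|^2\leq2\,\E|\C|\sum_x\pi(\|x\|/2)\leq C\,\E|\C|\;R^2\Psi(R)\lesssim n^6\pi(n)^3\, .$$
In the other direction, let $r=\lceil n^{1-\eps}\rceil$. By (\ref{compare}),
$$ \E\big[|\C|;\ 0\lr\partial B_r\big]\geq\chi(n)-\chi(r)\geq\chi(n)/2\, .$$
So the Cauchy--Schwarz inequality gives
$$ \E|\C|^2\geq\frac{\chi(n)^2}{4\pi(r)}\gtrsim n^{6-\eps}\pi(n)^3\, .$$
Thus $\E|\C|^2\approx n^6\pi(n)^3$, and (\ref{subcrit}) follows. \qed

\begin{thebibliography}{99}

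\bibitem{Aiz} M. Aizenman, On the number of incipient spanning clusters,
{\em Nuclear Phys. B} {\bf 485} (1997), 551--582.

\bibitem{BNP} I. Benjamini, A. Nachmias and Y. Peres, Is the critical percolation
probability local?, {\em Probab. Theory Related Fields} {\bf 149} (2011), 261--269.

\bibitem{BR} A. Blanc-Renaudie, Notes on Kozma and Nitzan's proof of
$\theta(p_c)=0$, preprint, arXiv:2610.10502.

\bibitem{BCKS} C. Borgs, J. T. Chayes, H. Kesten and J. Spencer, Uniform
boundedness of critical crossing probabilities implies hyperscaling,
{\em Random Structures Algorithms} {\bf 15} (1999), 368--413.

\bibitem{Cerf} R. Cerf, A lower bound on the two-arms exponent for critical
percolation on the lattice, {\em Ann. Probab.} {\bf 43} (2015), 2458--2480.

\bibitem{EH} P. Easo and T. Hutchcroft, The critical percolation probability is
local, arXiv:2310.10983.

\bibitem{FH} R. Fitzner and R. van der Hofstad, Mean-field behavior for
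nearest-neighbor percolation in $d>10$, {\em Electron. J. Probab.} {\bf 22}
(2017), no. 43.

\bibitem{Gou} J.-B. Gou\'er\'e, On the proof of the Kozma--Nitzan conjecture,
preprint, arXiv:2610.30063.

\bibitem{Gri} G. Grimmett, Percolation, 2nd edition, Springer, Berlin, 1999.

\bibitem{HS} T. Hara and G. Slade, Mean-field critical behaviour for percolation
in high dimensions, {\em Comm. Math. Phys.} {\bf 128} (1990), 333--391.

\bibitem{Hut} T. Hutchcroft, Critical long-range percolation II: Low effective
dimension, preprint (2025).

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, Random walks on discrete groups:
boundary and entropy, {\em Ann. Probab.} {\bf 11} (1983), 457--490.

\bibitem{Kes} H. Kesten, Scaling relations for 2D-percolation,
{\em Comm. Math. Phys.} {\bf 109} (1987), 109--156.

\bibitem{KNa} G. Kozma and A. Nachmias, Arm exponents in high dimensional
percolation, {\em J. Amer. Math. Soc.} {\bf 24} (2011), 375--409.

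\bibitem{KNi} G. Kozma and S. Nitzan, A reduction of the $\theta(p_c)=0$ problem
to a conjectured inequality, arXiv:2401.12397.

\bibitem{Led} J. Leder, $\theta(p_c)=0$ for Bernoulli bond percolation on $\Z^d$
in all dimensions $d\geq2$, in Lean 4/Mathlib (2026). Available at
\url{https://github.com/anthropics/formal-math}

\bibitem{OA1} OpenAI, Critical bond and site percolation on the cubic lattice,
preprint (2026). Available at \url{https://github.com/openai/math}

\bibitem{OA2} OpenAI, No percolation at criticality on quasi-transitive graphs,
preprint (2026). Available at \url{https://github.com/openai/math}

\bibitem{Tao} T. Tao, Sumset and inverse sumset theory for Shannon entropy,
{\em Combin. Probab. Comput.} {\bf 19} (2010), 603--639.

\bibitem{Tas} H. Tasaki, Hyperscaling inequalities for percolation,
{\em Comm. Math. Phys.} {\bf 113} (1987), 49--65.

\end{thebibliography}
\end{document}
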